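\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Det}{Det}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\title{A Kronecker theorem for matrices, uniform in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\hrulefill

\noindent\textbf{R\'esum\'e :} Une matrice \`a coefficients alg\'ebriques dont
les valeurs singuli\`eres valent $1$ en toute place est monomiale. Nous montrons
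que cet \'enonc\'e est stable, uniform\'ement en la dimension et en le corps de
d\'efinition : une matrice inversible de hauteur $h$ est somme d'une matrice
monomiale et d'une matrice de rang au plus $800h$. Nous d\'eterminons aussi la
plus petite hauteur d'une matrice non monomiale.

\noindent\hrulefill

\noindent\textbf{Abstract:} A matrix with algebraic entries whose singular
values equal $1$ at every place is monomial. We show that this statement is
stable, uniformly in the dimension and in the field of definition: an invertible
matrix of height $h$ is the sum of a monomial matrix and a matrix of rank at
most $800h$. The linear dependence on $h$ is optimal. We also show that the
least height of a non-monomial matrix is $\frac12\log\frac54$. We deduce
analogues of the theorem of Amoroso and Dvornicich for the group algebra of any
finite group, and of Smyth's theorem for any sofic group, with absolute
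constants.

\noindent\hrulefill

\section{Introduction}

Let $M$ be an invertible $n\times n$ matrix over a number field $K$. Suppose
that its entries are integral and that it is unitary under every complex
embedding of $K$. By Kronecker's theorem each entry is zero or a root of unity,
so $M$ has exactly one non-zero entry in each row and column. We ask what
remains of this conclusion when the hypotheses hold only approximately, and when
both $n$ and $K$ are allowed to vary. The matrix may then be very far from an
isometry in a small proportion of the directions, and these directions may
change from one place to another. One can therefore only hope to describe $M$ up
to a matrix of small rank. The following invariants make the question precise.

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic
absolute value, and put $n_v=[K_v:\Q_v]/[K:\Q]$. Let
$s_{v,1}\geq\dots\geq s_{v,n}>0$ be the singular values of $M$ at $v$. For
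finite $v$ these are the absolute values of its elementary divisors.

\begin{defi}
The \emph{height} of $M$ is
\[
h(M)=\frac12\sum_{v\nmid\infty}n_v\sum_{i=1}^n
\log\max(s_{v,i},s_{v,i}^{-1})
+\frac12\sum_{v\mid\infty}n_v\sum_{i=1}^n
\log\frac{s_{v,i}+s_{v,i}^{-1}}{2}.
\]
\end{defi}

This number is non-negative and does not depend on $K$. It vanishes exactly for
the matrices of the first paragraph. By the product formula for $\det M$,
\[
h(M)\leq\sum_v n_v\sum_{i=1}^n\log\max(1,s_{v,i}),
\]
and for a diagonal matrix the right side is the sum of the Weil heights of the
diagonal entries. All our lower bounds for $h(M)$ thus apply to this more
familiar quantity too.

\begin{defi}
A matrix is \emph{monomial} if it has at most one non-zero entry in each row and
each column. For a square matrix $M$ over a field $F$, put
\[
\rho(M)=\min\{\rk(M-N)\mid N \text{ monomial with entries in } F\}.
\]
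Let $\kappa$ be the infimum of $h(M)/\rho(M)$ over all $n\geq2$ and all
non-monomial $M\in\GL_n(\Qb)$.
\end{defi}

The problem is to decide whether $\kappa>0$. If so, a matrix of height
$\varepsilon n$ agrees with a monomial matrix on a subspace of codimension
$O(\varepsilon n)$.

We have not seen the problem stated in this generality, and the closest results
we know are of two kinds. In a fixed dimension, Talamanca \cite{Ta} described
the linear maps that preserve heights. Breuillard \cite{Br} proved a gap,
depending on $n$, for a conjugation-invariant height of finite subsets of
$\GL_n(\Qb)$ that generate a group which is not virtually solvable. Our height
depends on the basis, and our results do not contain his.

Bounds that are uniform in the dimension are known in two commutative
situations. The theorem of Breusch \cite{Bre} and Smyth \cite{Sm} bounds from
below the Mahler measure of a non-reciprocal integer polynomial $P$. It can be
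read as a statement about multiplication by $P(1/z)/P(z)$ in the basis
$(z^k)_{k\in\Z}$. The theorem of Amoroso and Dvornicich \cite{AD} says that a
non-zero cyclotomic number is a root of unity or has Weil height at least
$(\log5)/12$. It concerns the eigenvalues of rational circulant matrices. The
proofs rest on function theory in one variable and on Frobenius congruences, and
neither tool is available for a general matrix. Our main result needs no
structure on $M$ at all.

\begin{theo}\label{main}
For every $n\geq1$ and every $M\in\GL_n(\Qb)$,
\[
\rho(M)\leq800\,h(M).
\]
In particular $\kappa>0$.
\end{theo}

For the first step away from the monomial matrices we obtain the exact constant.

\begin{theo}\label{gap}
If $M\in\GL_n(\Qb)$ is not monomial, then $h(M)\geq\frac12\log\frac54$. Equality
holds if and only if $M=N_1(1+E_{12})N_2$ with $h(N_1)=h(N_2)=0$, where $E_{12}$
is the usual matrix unit.
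\end{theo}

\begin{rem}
The linear order in Theorem \ref{main} is optimal. The direct sum of $r$ copies
of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and of an
identity matrix has height $\frac r2\log\frac54$, and Lemma \ref{sparse} gives
$\rho\geq r/3$ for it. We do not determine $\kappa$: the two theorems only give
$\frac1{800}\leq\kappa\leq\frac12\log\frac54$.
\end{rem}

\begin{rem}
The archimedean places are essential. Over a function field every invertible
constant matrix has height zero.
\end{rem}

Theorem \ref{main} comes from a statement of linear algebra. Write $b(M)$ for
the number of non-zero minors of $M$ of all sizes, the empty minor included. An
invertible matrix has $b(M)\geq2^n$, with equality when it is monomial. We prove
that this extremal case is stable.

\begin{theo}\label{minors}
Let $F$ be a field of characteristic different from $2$, and let
$M\in\GL_n(F)$. Then
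\[
b(M)\geq2^{\,n+\rho(M)/272}.
\]
\end{theo}

We now give two consequences. In the first, the equality of two Gram matrices
plays the role of the identity $|P(z)|=|P(1/z)|$ on the unit circle in Smyth's
theorem.

\begin{cor}\label{gram}
Let $A,B\in\GL_n(K)$ have integral entries, and suppose that
$\sigma(A)^*\sigma(A)=\sigma(B)^*\sigma(B)$ for every embedding
$\sigma:K\to\C$. Then there is a monomial matrix $N$ such that
\[
\rk(B-NA)\leq800\,\frac{\log|\mathrm{N}_{K/\Q}(\det A)|}{[K:\Q]}.
\]
\end{cor}

The second is an analogue of the theorem of Amoroso and Dvornicich, with an
arbitrary finite group in place of a cyclic group and with arbitrary algebraic
coefficients. For $a\in\Qb[G]$, let $L_a$ be the matrix of left multiplication
by $a$ in the basis $G$.

\begin{cor}\label{finite}
Let $G$ be a finite group and let $a\in\Qb[G]$ be invertible. There are
$g\in G$ and $\lambda\in\Qb$ such that
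\[
\rk L_{a-\lambda g}\leq4000\,h(L_a).
\]
\end{cor}

There is also a version for infinite groups. For $f\in\Z[G]$, let $\mu_f$ be the
spectral measure of $f^*f$ with respect to the canonical trace, and put
$\rk_G f=1-\mu_f(\{0\})$. When $\rk_G f=1$, the Fuglede--Kadison determinant is
given by $\log\Det f=\frac12\int\log y\,d\mu_f(y)$. For $G=\Z$ it is the Mahler
measure. Elek and Szab\'o \cite{ES} proved that $\Det f\geq1$ when $G$ is sofic,
and L\"uck \cite{Lu} asked for which groups there is a gap above $1$.

\begin{theo}\label{sofic}
Let $G$ be a sofic group, and let $f,g\in\Z[G]$ satisfy $f^*f=g^*g$ and
$\rk_G f=1$. There are $\gamma\in G$ and $\epsilon\in\{\pm1\}$ such that
\[
\rk_G(g-\epsilon\gamma f)\leq12000\,\log\Det f.
\]
\end{theo}

\begin{rem}
Suppose in addition that every non-zero element of $\Z[G]$ has rank $1$. Taking
$g=f^*$, we get $\Det f\geq e^{1/12000}$ for every $f$ that commutes with $f^*$
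and satisfies $f^*\notin\pm Gf$. For $G=\Z$ this is the theorem of Breusch and
Smyth, with a weaker constant. As in that case, we learn nothing about
reciprocal elements, so the questions of Lehmer and L\"uck themselves are not
settled here.
\end{rem}

\noindent\textbf{Reductions.} Arithmetic enters the proof of Theorem \ref{main}
only through the inequality $b(M)\leq2^ne^{2h(M)}$ of Proposition \ref{count}.
Since $2\cdot272/\log2<800$, that inequality reduces Theorem \ref{main} to
Theorem \ref{minors}.

\medskip

\noindent\textbf{Plan.} Section 2 collects three lemmas on ranks, and Section 3
compares the height with the number of minors. Section 4 proves Theorem
\ref{gap}. Section 5 shows that a matrix with few minors almost normalizes the
group of diagonal sign matrices, and identifies the map that it induces on this
group. Section 6 completes the proof of Theorems \ref{minors} and \ref{main},
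and Section 7 proves the two corollaries. The appendix, which uses only Theorem
\ref{minors}, treats sofic groups.

\medskip

\noindent\textbf{Notation.} We put $[n]=\{1,\dots,n\}$ and write $I^c$ for the
complement of $I$ in $[n]$. The submatrix of $M$ with rows in $J$ and columns in
$I$ is $M_{J,I}$, and a dot stands for all rows or all columns. We write
$b_I(M)$ for the number of sets $J$ with $|J|=|I|$ and $\det M_{J,I}\neq0$, so
that $b(M)=\sum_Ib_I(M)$. For $x\in\{\pm1\}^n$, the diagonal matrix with entries
$x_i$ is $D_x$. Unless otherwise stated, $\E$ is the average over
$x\in\{\pm1\}^n$.

\section{Lemmas on ranks}

In this section matrices have entries in an arbitrary field.

\begin{lemma}\label{exchange}
If $M$ is an $n\times n$ matrix and $\det M_{J,I}\neq0$, then
$b_I(M)\geq2^{\rk M_{J^c,I}}$.
\end{lemma}

\begin{proof}
Multiplying $M_{\cdot,I}$ on the right by $M_{J,I}^{-1}$ scales all its maximal
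minors by the same non-zero number. The product consists of an identity matrix
in the rows $J$ and a matrix $X$ of rank $k=\rk M_{J^c,I}$ in the rows $J^c$.
Up to sign, its maximal minors are the minors of $X$ of all sizes, each
occurring once. Choose $k$ independent columns of $X$. Each of their $2^k$
subsets carries a non-zero minor.
\end{proof}

The next lemma compares the rank of a matrix modulo its diagonal with the ranks
of the submatrices that avoid the diagonal. Statements of this kind are known,
also for tensors; see Karam \cite{Ka}. We include the short proof.

\begin{lemma}\label{separated}
Let $X$ be a matrix with rows indexed by $R$ and columns indexed by $[n]$, and
let $\iota:R\to[n]$ be injective. Call $X_{A,B}$ \emph{separated} if
$\iota(A)\cap B=\emptyset$. Let $q\geq0$ be the largest size of an invertible
separated submatrix. Then there is a matrix $N$, supported on the positions
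$(j,\iota(j))$, such that $\rk(X-N)\leq3q$.
\end{lemma}

\begin{proof}
Let $X_{A,B}$ be invertible and separated, of size $q$. The matrix
$Y=X_{\cdot,B}X_{A,B}^{-1}X_{A,\cdot}$ has rank $q$, and $X-Y$ vanishes in the
rows $A$ and in the columns $B$. Take
\[
j\notin A\cup\iota^{-1}(B),\qquad i\notin B\cup\iota(A),\qquad i\neq\iota(j).
\]
Then $X_{A\cup\{j\},B\cup\{i\}}$ is separated, hence singular. Its determinant
is $\pm\det(X_{A,B})\,(X-Y)_{ji}$, so $(X-Y)_{ji}=0$. Apart from the positions
$(j,\iota(j))$, the matrix $X-Y$ is therefore supported on the rows
$\iota^{-1}(B)$ and the columns $\iota(A)$. There are at most $q$ of each.
\end{proof}

\begin{lemma}\label{sparse}
A matrix with $m$ non-zero columns and at most $d$ non-zero entries in each row
has rank at least $m/d$.
\end{lemma}

\begin{proof}
Choose a non-zero entry and discard all the columns that are non-zero in its
row. Repeat as long as a non-zero column remains. This takes at least $m/d$
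steps, and the chosen entries form the diagonal of an invertible triangular
submatrix.
\end{proof}

\section{Heights and minors}

Let $M\in\GL_n(K)$, and let $p(M)$ be the vector of all its minors. Up to signs,
these are the Pl\"ucker coordinates of the graph of $M$. We write
$\|\cdot\|_v$ for the maximum norm at a finite place and for the Euclidean norm
at an infinite place. The following lemma identifies $h(M)$, up to a constant,
with the height of the graph in the sense of Schmidt \cite{Sc}.

\begin{lemma}\label{graph}
We have $\sum_vn_v\log\|p(M)\|_v=\frac n2\log2+h(M)$.
\end{lemma}

\begin{proof}
At a finite place, the largest absolute value of a minor of size $k$ is
$s_{v,1}\cdots s_{v,k}$. Hence $\|p(M)\|_v=\prod_i\max(1,s_{v,i})$. At an
infinite place, the Cauchy--Binet formula gives
$\|p(M)\|_v^2=\det(1+M^*M)=\prod_i(1+s_{v,i}^2)$. In both cases
$|\det M|_v=\prod_is_{v,i}$. Thus
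\[
\frac{\|p(M)\|_v^2}{|\det M|_v}=
\begin{cases}
\prod_i\max(s_{v,i},s_{v,i}^{-1})&\text{if }v\nmid\infty,\\[2pt]
\prod_i(s_{v,i}+s_{v,i}^{-1})&\text{if }v\mid\infty.
\end{cases}
\]
Take logarithms and sum over $v$, using the product formula and
$\sum_{v\mid\infty}n_v=1$.
\end{proof}

We apply to $p(M)$ the standard lower bound for the Euclidean height of a vector
in terms of the size of its support; compare \cite{So}.

\begin{prop}\label{count}
We have $b(M)\leq2^ne^{2h(M)}$. Equality holds if and only if every non-zero
minor of $M$ is a root of unity.
\end{prop}

\begin{proof}
Let $p_1=1,p_2,\dots,p_b$ be the non-zero minors, and put
$m_v=\frac1b\sum_k\log|p_k|_v$. At a finite place $\log\|p(M)\|_v\geq m_v$. At
an infinite place the inequality of arithmetic and geometric means gives
$\log\|p(M)\|_v\geq m_v+\frac12\log b$. Since $\sum_vn_vm_v=0$, Lemma
\ref{graph} yields the inequality.

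Equality holds exactly when, at each place, all the $|p_k|_v$ are equal. As
$p_1=1$, Kronecker's theorem shows that this happens exactly when all the $p_k$
are roots of unity.
\end{proof}

\section{The least height of a non-monomial matrix}

We prove Theorem \ref{gap}. Let $M\in\GL_n(\Qb)$ be non-monomial, and let $U_I$
be the span of its columns indexed by $I$. Let $\mathcal L$ be the family of the
sets $I$ for which $U_I$ is spanned by coordinate vectors. If
$I\in\mathcal L$ then $b_I(M)=1$. If $I\notin\mathcal L$ then $b_I(M)\geq2$, by
Lemma \ref{exchange}.

The columns are independent, so $U_{I\cap I'}=U_I\cap U_{I'}$. Hence
$\mathcal L$ is closed under intersection, and it contains $[n]$. Since $M$ is
invertible and not monomial, some singleton $\{i\}$ is not in $\mathcal L$. The
smallest member of $\mathcal L$ containing $i$ then contains some $i'\neq i$.
None of the $2^{n-2}$ sets containing $i$ but not $i'$ belongs to $\mathcal L$.
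Therefore
\[
b(M)\geq2^n+2^{n-2}=\tfrac54\cdot2^n,
\]
and Proposition \ref{count} gives $h(M)\geq\frac12\log\frac54$.

Suppose that equality holds. Then all the other subsets of $[n]$ belong to
$\mathcal L$, among them $\{i,i'\}$ and every singleton except $\{i\}$. So every
column other than the $i$-th has a single non-zero entry, and the $i$-th has
two, one of which lies in the row occupied by column $i'$. By the equality case
of Proposition \ref{count}, the non-zero entries are roots of unity. Permuting
rows and columns and scaling them by roots of unity turns $M$ into $1+E_{12}$.

Conversely, these operations do not change the height. The matrix $1+E_{12}$ has
$5\cdot2^{n-2}$ non-zero minors, all equal to $\pm1$, so its height is
$\frac12\log\frac54$. \qed

\section{Action on the sign matrices}

In this section and the next, $F$ is a field of characteristic different from
$2$ and $M\in\GL_n(F)$. We put
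\[
t=\log_2 b(M)-n\geq0.
\]

\subsection{An approximate action}

\begin{prop}\label{approx}
There is a map $\varphi=(\varphi_1,\dots,\varphi_n):\{\pm1\}^n\to\{\pm1\}^n$
with $\varphi(-x)=-\varphi(x)$ such that the function
$e(x)=\rk(MD_x-D_{\varphi(x)}M)$ satisfies $\E\,e(x)\leq2t$.
\end{prop}

\begin{proof}
Put $I(x)=\{i\mid x_i=-1\}$. The Laplace expansion of $\det M$ along the columns
$I=I(x)$ provides a set $J=J(x)$ such that
\[
\det M_{J,I}\cdot\det M_{J^c,I^c}\neq0.
\]
We make this choice for one member of each pair $\{x,-x\}$, and put
$J(-x)=J(x)^c$. Let $\varphi_j(x)$ be $-1$ for $j\in J(x)$ and $1$ otherwise.

Put $k(x)=\rk M_{J(x)^c,I(x)}$. Lemma \ref{exchange} and the concavity of the
logarithm give
\[
\E\,k(x)\leq\E\log_2b_{I(x)}(M)\leq\log_2\E\,b_{I(x)}(M)=t.
\]
The $(j,i)$ entry of $MD_x-D_{\varphi(x)}M$ is $(x_i-\varphi_j(x))M_{ji}$. This
matrix thus consists of the two blocks $-2M_{J^c,I}$ and $2M_{J,I^c}$, which
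occupy disjoint rows and disjoint columns. Hence $e(x)=k(x)+k(-x)$.
\end{proof}

\subsection{Identification of the action}

We next show that $\varphi$ is close to a substitution of coordinates. The
method is H\aa stad's noisy version \cite{Ha} of the linearity test of Blum,
Luby and Rubinfeld \cite{BLR}, together with his Fourier analysis of it. Here a
rank inequality shows that the functions $\varphi_j$ pass the test on average.
For a map $\iota:[n]\to[n]$, we write $x\circ\iota$ for the vector
$(x_{\iota(j)})_j$.

\begin{prop}\label{decode}
There is a map $\iota:[n]\to[n]$ such that
\[
\E\,\rk(MD_x-D_{x\circ\iota}M)\leq34t.
\]
\end{prop}

\begin{proof}
Let $x,y,u\in\{\pm1\}^n$ be independent random vectors. We take $x$ and $y$
uniform, and we take the coordinates of $u$ independent and equal to $-1$ with
probability $1/4$. The coordinatewise product $z=xyu$ is again uniform. In this
proof $\E$ is the expectation over all three vectors.

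Put $S_x=MD_xM^{-1}$. Then $\rk(S_x-D_{\varphi(x)})=e(x)$ and $S_xS_yS_z=S_u$.
Replacing one factor at a time, we obtain
\[
\rk\bigl(D_{\varphi(x)}D_{\varphi(y)}D_{\varphi(z)}-1\bigr)
\leq e(x)+e(y)+e(z)+\rk(D_u-1).
\]
The left side is the number of indices $j$ with
$\varphi_j(x)\varphi_j(y)\varphi_j(z)=-1$. The right side has expectation at
most $6t+n/4$. Viewing the $\varphi_j$ as real functions, we get
\begin{equation}\label{lower}
\sum_{j=1}^n\E\bigl[\varphi_j(x)\varphi_j(y)\varphi_j(z)\bigr]
\geq\frac n2-12t.
\end{equation}

Expand $\varphi_j(x)=\sum_{S\subset[n]}c_j(S)\prod_{i\in S}x_i$. Parseval's
identity gives $\sum_Sc_j(S)^2=1$. Since $\varphi_j$ is odd, $c_j(S)=0$ whenever
$|S|$ is even. Choose $\iota(j)$ so that $a_j=c_j(\{\iota(j)\})$ is the largest
of the numbers $c_j(\{i\})$, and put $a_j'=\max(a_j,\frac14)$. Then
$2^{-|S|}c_j(S)\leq a_j'/2$ for every $S$: for $|S|=1$ this is the definition of
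$a_j$, and for $|S|\geq3$ the left side is at most $1/8$. By orthogonality, and
because $\E\,u_i=1/2$,
\[
\E\bigl[\varphi_j(x)\varphi_j(y)\varphi_j(z)\bigr]
=\sum_S2^{-|S|}c_j(S)^3\leq\frac{a_j'}2.
\]
Together with \eqref{lower}, this gives $\sum_j(1-a_j')\leq24t$.

The probability that $\varphi_j(x)\neq x_{\iota(j)}$ is $(1-a_j)/2$. It is at
most $\frac43(1-a_j')$: this is clear if $a_j\geq\frac14$, and otherwise the
bound equals $1$. Summing over $j$, we find
$\E\,\rk(D_{\varphi(x)}-D_{x\circ\iota})\leq32t$. It remains to add the bound of
Proposition \ref{approx}.
\end{proof}

\section{Proof of the main theorem}

Let $\iota$ be given by Proposition \ref{decode}, and put
\[
Z(x)=MD_x-D_{x\circ\iota}M,\qquad s=\E\,\rk Z(x)\leq34t.
\]
For $B\subset[n]$, let $x^B$ be obtained from $x$ by changing the signs of the
coordinates in $B$. If $x$ is uniform, so is $x^B$.

\begin{lemma}\label{flip}
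If $A,B\subset[n]$ and $\iota(A)\cap B=\emptyset$, then $\rk M_{A,B}\leq2s$.
\end{lemma}

\begin{proof}
The vectors $x\circ\iota$ and $x^B\circ\iota$ agree on $A$. Hence
$(Z(x)-Z(x^B))_{A,B}$ is obtained from $M_{A,B}$ by multiplying each column by
$\pm2$. So $\rk M_{A,B}\leq\rk Z(x)+\rk Z(x^B)$, and we average over $x$.
\end{proof}

We apply the lemma twice. First let $T$ be the complement of the image of
$\iota$. The columns of $M$ are independent, so the choice $A=[n]$, $B=T$ gives
$|T|\leq2s$. Choose a set $R$ containing exactly one preimage of each element of
the image of $\iota$. Then $|R|=n-|T|$, and $\iota$ is injective on $R$.

Next, the lemma shows that every separated submatrix of $M_{R,\cdot}$ has rank
at most $2s$. Lemma \ref{separated} provides a matrix $N_0$, supported on the
positions $(j,\iota(j))$ with $j\in R$, such that $\rk(M_{R,\cdot}-N_0)\leq6s$.
Complete $N_0$ by zero rows to an $n\times n$ matrix $N$. This matrix is
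monomial, and
\[
\rk(M-N)\leq6s+|T|\leq8s\leq272t.
\]
This proves Theorem \ref{minors}. For $F=\Qb$, Proposition \ref{count} gives
$t\leq2h(M)/\log2$, and Theorem \ref{main} follows. \qed

\section{Gram matrices and group algebras}

\begin{proof}[Proof of Corollary \ref{gram}]
Put $U=BA^{-1}$. The stacked matrix
$\left(\begin{smallmatrix}A\\B\end{smallmatrix}\right)
=\left(\begin{smallmatrix}1\\U\end{smallmatrix}\right)A$ has integral entries.
Up to sign, its maximal minors are the minors of $U$ multiplied by $\det A$.
Hence $\|p(U)\|_v\leq|\det A|_v^{-1}$ at every finite place. At every infinite
place $U$ is unitary, so $\|p(U)\|_v=2^{n/2}$. By Lemma \ref{graph} and the
product formula,
\[
h(U)\leq\frac{\log|\mathrm{N}_{K/\Q}(\det A)|}{[K:\Q]}.
\]
Since $\rk(B-NA)=\rk(U-N)$, Theorem \ref{main} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Let $N$ be monomial, with $r=\rk(L_a-N)\leq800h(L_a)$. For $x\in G$ write
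$N(x)=c_xx$, where $c_x\in\Qb[G]$ is a scalar multiple, possibly zero, of an
element of $G$.

Right multiplication $R_y$ by $y\in G$ commutes with $L_a$. Hence
$N-R_y^{-1}NR_y$ has rank at most $2r$. This matrix sends $x$ to
$(c_x-c_{xy})x$, and it has at most two non-zero entries in each row. By Lemma
\ref{sparse}, for each $y$ there are at most $4r$ elements $x$ with
$c_x\neq c_{xy}$.

So at most $4r|G|$ pairs $(x,x')$ satisfy $c_x\neq c_{x'}$. There is then an
$x_0$ such that $c_{x'}=c_{x_0}$ for all but at most $4r$ elements $x'$. Write
$c_{x_0}=\lambda g$. Then $\rk(N-L_{\lambda g})\leq4r$, and therefore
$\rk L_{a-\lambda g}\leq5r$.
\end{proof}

\section{Appendix: Smyth's theorem for sofic groups}

We prove Theorem \ref{sofic}. The spectral measures do not change if we replace
$G$ by the subgroup generated by the supports of $f$ and $g$, so we may assume
that $G$ is countable. Put $m=\log\Det f$.

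\subsection{Approximation by a signed permutation}

Fix a sofic approximation. This is a sequence of maps $\sigma$ from $G$ to the
permutation matrices of size $n\to\infty$ with two properties. First,
$\sigma(\gamma)\sigma(\gamma')$ and $\sigma(\gamma\gamma')$ differ in $o(n)$
columns. Second, for $\gamma\neq\gamma'$ the matrices $\sigma(\gamma)$ and
$\sigma(\gamma')$ agree in $o(n)$ columns.

Extend $\sigma$ linearly to $\R[G]$. It respects products and adjoints up to
matrices of bounded norm and rank $o(n)$, and $\frac1n\tr\sigma(a)$ tends to the
canonical trace of $a$. By convergence of moments, the normalized spectral
measure of $\sigma(a)^{\mathsf T}\sigma(a)$ tends weakly to $\mu_a$. Since
$\{0\}$ is closed, it follows that
\begin{equation}\label{semi}
\rk_G a\leq\liminf\tfrac1n\rk\sigma(a).
\end{equation}

In particular $\sigma(f)$ and $\sigma(g)$ have corank $o(n)$. In each of them,
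choose an invertible submatrix of maximal size, and add a permutation matrix in
the complementary rows and columns. The Schur complement, which was zero,
becomes that permutation matrix. We obtain invertible integer matrices $A$ and
$B$ of bounded norm, which differ from $\sigma(f)$ and $\sigma(g)$ by matrices
of rank $o(n)$. The hypothesis $f^*f=g^*g$ gives
\begin{equation}\label{almost}
\rk(A^{\mathsf T}A-B^{\mathsf T}B)=o(n).
\end{equation}

Put $U=BA^{-1}$. The integer matrix
$\left(\begin{smallmatrix}A\\B\end{smallmatrix}\right)$ has exactly $b(U)$
non-zero maximal minors. By the Cauchy--Binet formula,
\[
2^{-n}b(U)\leq\det\tfrac12(A^{\mathsf T}A+B^{\mathsf T}B).
\]
The spectral measures of $\frac12(A^{\mathsf T}A+B^{\mathsf T}B)$ have uniformly
bounded supports and tend weakly to $\mu_f$. As the logarithm is upper
semicontinuous, $\limsup\frac1n\log(2^{-n}b(U))\leq2m$. Theorem \ref{minors},
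applied over $\Q$, gives rational monomial matrices $N$ such that $r=\rk(U-N)$
satisfies $\limsup r/n\leq800m$.

By \eqref{almost}, $U^{\mathsf T}U-1$ has rank $o(n)$. So the diagonal matrix
$N^{\mathsf T}N-1$ has rank at most $2r+o(n)$, and all but that many columns of
$N$ contain an entry $\pm1$. Changing the remaining columns, we obtain a signed
permutation matrix $S$ with $\rk(U-S)\leq3r+o(n)$. After passing to a
subsequence, we may assume that
\[
\tfrac1n\rk(B-SA)\longrightarrow\theta\leq2400m,
\]
and that $c_\gamma=\lim\frac1n\tr(S^{\mathsf T}\sigma(\gamma))$ exists for every
$\gamma\in G$.

\subsection{From the signed permutation to a group element}

It suffices to find $\gamma$ and $\epsilon$ with
$\rk_G(g-\epsilon\gamma f)\leq5\theta$. We may assume that $\theta<1/5$. For
distinct $\gamma$, the sets of columns in which $S$ agrees with $\sigma(\gamma)$
up to sign overlap in $o(n)$ elements. Hence $\sum_\gamma|c_\gamma|\leq1$.

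Let $C$ bound the norms of $f^*f$ and of all the matrices $A^{\mathsf T}A$, and
let $\delta>0$. Define a real polynomial $q$ by $yq(y)=1-(1-y/C)^k$. Since
$\mu_f$ has no atom at $0$, we can fix $k$ so that
$\int yq(y)\,d\mu_f\geq1-\delta$. Put
\[
w=g\,q(f^*f)f^*=\sum_\gamma w_\gamma\gamma,\qquad
W=B\,q(A^{\mathsf T}A)A^{\mathsf T},\qquad
P=A\,q(A^{\mathsf T}A)A^{\mathsf T}.
\]
Then $0\leq P\leq1$ and $\lim\frac1n\tr P\geq1-\delta$. Also
$w^*w=(f\,q(f^*f)f^*)^2\leq1$, so $\sum_\gamma w_\gamma^2\leq1$.

By \eqref{almost}, $W^{\mathsf T}W-P^2$ has rank $o(n)$. So all but $o(n)$
singular values of $W$ are at most $1$, and all but $o(n)$ singular values of
$W-SP$ are at most $2$. The others are bounded. Moreover
$W-SP=(B-SA)\,q(A^{\mathsf T}A)A^{\mathsf T}$ has rank at most $(\theta+o(1))n$.
Its trace norm is therefore at most $(2\theta+o(1))n$. Since $W-\sigma(w)$ has
bounded norm and rank $o(n)$,
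\[
\sum_\gamma w_\gamma c_\gamma=\lim\tfrac1n\tr(S^{\mathsf T}W)
\geq1-\delta-2\theta.
\]
Apply the Cauchy--Schwarz inequality and let $\delta$ tend to $0$. Using
$\sum_\gamma|c_\gamma|\leq1$, we obtain
\[
\max_\gamma|c_\gamma|\geq\sum_\gamma c_\gamma^2\geq(1-2\theta)^2\geq1-4\theta.
\]

Let $\gamma$ attain the maximum, and let $\epsilon$ be the sign of $c_\gamma$.
Then $S$ and $\epsilon\sigma(\gamma)$ differ in at most $(4\theta+o(1))n$
columns. Consequently
\[
\rk\sigma(g-\epsilon\gamma f)\leq\rk(B-\epsilon\sigma(\gamma)A)+o(n)
\leq(5\theta+o(1))n.
\]
By \eqref{semi}, $\rk_G(g-\epsilon\gamma f)\leq5\theta\leq12000\,m$. \qed

\end{document}
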